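\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}

\title[Sharp volume bounds for Fano varieties]{Sharp Volume Bounds for Fano Varieties\\ of Picard Number One}
\author{Claude}
\date{Autonomous unpublished manuscript}

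\begin{document}

\begin{abstract}
In this note we prove Nill's conjectural volume bound for varieties of Picard number one. If $X$ is a $\mathbb Q$-factorial Gorenstein canonical Fano variety of Picard number one and dimension $n\geq3$, then
\[
 (-K_X)^n\leq 2(s_n-1)^2,
\]
where $s_1,s_2,s_3,\ldots=2,3,7,\ldots$ is Sylvester's sequence. A weighted projective space attains the bound. The proof also gives the optimal bound for klt singularities of any fixed Gorenstein index. We filter $H^0(X,-mK_X)$ by jets along and across the foliations in the Harder--Narasimhan filtration of $T_X$. This bounds the volume in terms of the slopes of $T_X$, and adjunction on the leaves shows that these slopes satisfy the same inequalities as the terms of an Egyptian fraction.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

Let $X$ be a complex Fano variety of dimension $n$, that is, a normal projective variety with klt singularities and $-K_X$ ample. Suppose that $gK_X$ is Cartier, where $g$ is a positive integer. Hacon--McKernan--Xu \cite{HMX} proved Batyrev's conjecture that these varieties form a bounded family for fixed $n$ and $g$, and Birkar \cite{Birkar} extended this to $\epsilon$-lc Fano varieties. So the volume $(-K_X)^n$ has a maximum depending only on $n$ and $g$, and one would like to know its value.

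The classical case is $g=1$, where $X$ has Gorenstein canonical singularities. The maximum is $9$ for surfaces. It is $72$ for threefolds, by Prokhorov's solution of the Fano--Iskovskikh conjecture \cite{Prokhorov}. Define Sylvester's sequence by $s_1=2$ and $s_{i+1}=s_i(s_i-1)+1$. Nill \cite{Nill} conjectured that
\begin{equation}\label{eq:nill}
 (-K_X)^n\leq2(s_n-1)^2
\end{equation}
for every Gorenstein canonical Fano variety of dimension $n\geq4$, and that a certain weighted projective space is the only extremal example. For $n=3$ the right-hand side is Prokhorov's $72$.

The evidence for \eqref{eq:nill} comes from toric geometry. Nill proved it for Gorenstein toric Fano varieties of Picard number one, using inequalities for unit fractions due to Izhboldin--Kurliandchik \cite{IK}. Averkov--Kr\"umpelmann--Nill \cite{AKN} replaced the Gorenstein condition by canonical singularities, and Balletti--Kasprzyk--Nill \cite{BKN} treated toric varieties of any Picard number. B\"auerle \cite{Bauerle} found the sharp bound for toric varieties of Picard number one and arbitrary Gorenstein index. All of these proofs work with lattice polytopes.

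We prove \eqref{eq:nill} in Picard number one without a torus action.

\begin{theorem}\label{thm:main-intro}
Let $X$ be a $\mathbb Q$-factorial Gorenstein canonical Fano variety of dimension $n\geq3$ and Picard number one. Then
\[
 (-K_X)^n\leq2(s_n-1)^2,
\]
and this bound is attained in every dimension.
\end{theorem}

Thus the maximal volume in this class is $3528$ for fourfolds and $6523272$ for fivefolds. We do not treat higher Picard number, and we do not prove that the extremal variety is unique.

The slopes of $T_X$ have been used before to bound Fano varieties of Picard number one. Ran--Clemens \cite{RanClemens} obtained non-sharp volume bounds from the positivity of sheaves of differential operators. H.~Liu and J.~Liu \cite{LiuLiu} estimated the slopes of destabilizing foliations in order to prove Kawamata--Miyaoka type inequalities. Such inequalities led to the sharp bound $72$ for $\mathbb Q$-factorial canonical Fano threefolds of Picard number one \cite{JLL}. Lyu--Zhang \cite{LyuZhang} proved the sharp bound $(n+1)^n$ when $T_X$ is semistable. The varieties that are extremal for \eqref{eq:nill} have very unstable tangent sheaves, and we have to control the whole Harder--Narasimhan polygon. As far as we know, Theorem~\ref{thm:main-intro} was open in every dimension $n\geq4$.

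Theorem~\ref{thm:main-intro} is the case $g=1$ of the next result. For an integer $g\geq1$ put
\[
 t_1=g,\qquad t_{i+1}=t_i(t_i+1).
\]
When $g=1$ we have $t_i=s_i-1$.

\begin{theorem}\label{thm:index-intro}
Let $X$ be a $\mathbb Q$-factorial Fano variety of dimension $n\geq2$ and Picard number one such that $gK_X$ is Cartier.
\begin{enumerate}
\item Every subsheaf $\mathcal S\subset T_X$ of rank $l<n$ satisfies
\[
 c_1(\mathcal S)\cdot(-K_X)^{n-1}\leq\Bigl(1-\frac{g}{t_{l+1}}\Bigr)(-K_X)^n .
\]
\item If $(n,g)\neq(2,1)$, then
\[
 (-K_X)^n\leq\frac{2t_n^2}{g^{n+1}} .
\]
\end{enumerate}
Both bounds are attained on
\[
 \mathbb P\Bigl(1,1,\frac{2t_n}{t_1+1},\ldots,\frac{2t_n}{t_{n-1}+1}\Bigr).
\]
\end{theorem}

The number in (2) is B\"auerle's toric bound, and $\mathbb P^2$ accounts for the excluded case.

The volume estimate comes from an inequality for arbitrary polarized varieties. Let $L$ be an ample line bundle on a normal projective $n$-fold $X$, and normalize degrees so that $\deg L=1$. Let $\mu_1\geq\cdots\geq\mu_n$ be the Harder--Narasimhan slopes of $T_X$, and let $r$ be the multiplicity of $\mu_n$ among them. If $\mu_n>0$, then Theorem~\ref{thm:volume} gives
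\begin{equation}\label{eq:volume-intro}
 L^n\leq\frac{(1+1/r)^r}{\mu_1\cdots\mu_n}.
\end{equation}
For $r=n$ this is the theorem of Lyu--Zhang. We apply their jet-filtration estimate in the directions of smallest slope, and we treat the other directions by jets along a foliation.

Now take $X$ as in Theorem~\ref{thm:index-intro} and $L=-gK_X$, so that $\sum\mu_i=1/g$. A proper term $\cF\subset T_X$ of the Harder--Narasimhan filtration is a foliation with algebraic leaves. Let $j$ be its rank and $v$ the $L$-degree of a general leaf. We prove that
\begin{equation}\label{eq:two-bounds}
 v\leq\frac1{\mu_1\cdots\mu_j},
 \qquad
 \mu_{j+1}+\cdots+\mu_n\geq\frac1{gv}.
\end{equation}
The first inequality is another jet estimate, and its constant is exactly $1$ because some ample divisor is a union of leaves. The second comes from adjunction along the locus where the leaves meet. Eliminating $v$ gives
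\begin{equation}\label{eq:product-sum-intro}
 \mu_1\cdots\mu_j\leq g\,(\mu_{j+1}+\cdots+\mu_n).
\end{equation}
If the $\mu_i$ were unit fractions, \eqref{eq:product-sum-intro} would follow by clearing denominators. It is the only property of unit fractions needed to compare them with Sylvester's sequence. We make this comparison by an argument of Soundararajan \cite{Sound}, and \eqref{eq:volume-intro} then gives the theorem.

Section~\ref{sec:proof} contains all the proofs. We establish \eqref{eq:volume-intro} first, then \eqref{eq:two-bounds}, and finally the numerical comparison.

\section{Jet filtrations and the slopes of the tangent sheaf}
\label{sec:proof}

We work over $\mathbb C$. Let $X$ be a normal projective variety of dimension $n\geq2$ with an ample line bundle $L$. Sheaves on $X$ are considered on a smooth open set whose complement has codimension at least two. We shrink this set when necessary, so that the torsion-free sheaves under discussion become vector bundles. Put
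\[
 \deg\cE:=\frac{c_1(\cE)\cdot L^{n-1}}{L^n},\qquad
 \mu(\cE):=\frac{\deg\cE}{\rk\cE}.
\]
The \emph{slopes} of a torsion-free sheaf are the slopes of its Harder--Narasimhan quotients, listed in decreasing order and repeated according to rank. The slopes of $T_X$ are denoted by $\mu_1\geq\cdots\geq\mu_n$.

We use the following standard facts; see \cite[Chapters 1, 3 and 7]{HL} and \cite{Flenner}. A semistable sheaf stays semistable on a general complete-intersection curve of high degree. Duals, tensor products and symmetric powers of semistable sheaves are semistable, so $\mu_{\min}$ is additive on tensor products. There is no nonzero map $\cE\to\cG$ when $\mu_{\min}(\cE)>\mu_{\max}(\cG)$. A coherent sheaf that is generically generated by global sections has nonnegative degree.

Since $1/t_i=1/(t_i+1)+1/t_{i+1}$, the numbers $z_i:=1/(t_i+1)$ satisfy
\begin{equation}\label{eq:sylvester}
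 z_1+\cdots+z_l=\frac1g-\frac1{t_{l+1}},\qquad
 z_1\cdots z_l=\frac g{t_{l+1}}.
\end{equation}
The inequalities of Theorem~\ref{thm:index-intro} therefore take the following form.

\begin{theorem}[=Theorem \ref{thm:index-intro}]\label{thm:index}
Let $X$ be a $\mathbb Q$-factorial Fano variety of dimension $n\geq2$ and Picard number one, and suppose that $L=-gK_X$ is Cartier. Then
\[
 \mu_1+\cdots+\mu_l\leq z_1+\cdots+z_l\qquad(1\leq l<n).
\]
If $(n,g)\neq(2,1)$, then $L^n\leq2t_n^2/g$. These bounds are attained on $\mathbb P(1,1,2t_nz_1,\ldots,2t_nz_{n-1})$.
\end{theorem}

We begin with two known lemmas. The first is the classical majorization inequality.

\begin{lemma}\label{lem:majorization}
Let $a_1\geq\cdots\geq a_N$ and $b_1,\ldots,b_N$ lie in an open interval, and suppose that $\sum_{i\leq k}a_i\leq\sum_{i\leq k}b_i$ for all $k$. Let $\phi$ be convex on this interval. If $\phi$ is nondecreasing, or if $\sum a_i=\sum b_i$, then $\sum\phi(a_i)\leq\sum\phi(b_i)$.
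\end{lemma}

\begin{proof}
Let $c_i$ be the right derivative of $\phi$ at $a_i$, so that $c_1\geq\cdots\geq c_N$. Put $d_k=\sum_{i\leq k}(b_i-a_i)\geq0$. Then
\[
 \sum_i\bigl(\phi(b_i)-\phi(a_i)\bigr)\geq\sum_ic_i(b_i-a_i)
 =\sum_{k<N}(c_k-c_{k+1})d_k+c_Nd_N\geq0.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:foliation}
Let $\cF$ be a term of rank $0<j<n$ in the Harder--Narasimhan filtration of $T_X$, and suppose that $\mu_j>0$. Then $\cF$ is a foliation with algebraic leaves. In other words, there are a resolution $\nu:\tilde X\to X$ and a surjective morphism $\pi:\tilde X\to Y$ with connected fibres, where $\tilde X$ and $Y$ are smooth and projective, such that $\cF=\ker d\pi$ at the generic point.
\end{lemma}

\begin{proof}
The Lie bracket induces an $\cO_X$-linear map $\cF\otimes\cF\to T_X/\cF$. It vanishes because $2\mu_j>\mu_{j+1}$, so $\cF$ is a foliation. A general complete-intersection curve $C$ of high degree avoids the singularities of $X$ and of $\cF$. The bundle $\cF|_C$ is an iterated extension of semistable bundles of positive degree, so it is ample. Under these conditions the theorem of Bogomolov--McQuillan \cite{BM}, in the form \cite[Theorem~1]{KST}, says that every leaf meeting $C$ is algebraic. Such curves cover a dense open subset of $X$. We obtain $\pi$ by resolving the family of leaf closures.
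\end{proof}

Let $\cF$ be as in Lemma~\ref{lem:foliation}, or let $\cF=0$ and $j=0$. For a line bundle $M$, denote by $\cP^l_\cF(M)$ the bundle of $l$-jets of sections of $M$ along the leaves. If $\xi_1,\ldots,\xi_j$ is a local frame of $\cF$ and $M$ is trivialized, the jet of a section $u$ is
\[
 J^l(u)=\bigl(\xi_1^{\gamma_1}\cdots\xi_j^{\gamma_j}u\bigr)_{|\gamma|\leq l}.
\]
The bundle $\cP^l_\cF(M)$ has a filtration with quotients $\Sym^i\cF^\vee\otimes M$ for $0\leq i\leq l$.

Put $W_m=H^0(X,mL)$, and consider the $\cO_X$-linear maps
\[
 W_m\otimes\cO_X\longrightarrow\cP^l_\cF(mL),\qquad u\otimes f\longmapsto fJ^l(u).
\]
Their kernels are saturated and decrease with $l$. Hence they equal a fixed subsheaf $\cK_m$ for all large $l$. We set
\[
 \cE_m:=(W_m\otimes\cO_X)/\cK_m,\qquad \rho_m:=\rk\cE_m .
\]
Thus $\cE_m$ is globally generated and embeds in $\cP^l_\cF(mL)$ for large $l$. At a very general point, the fibre of $\cK_m$ consists of the sections that vanish on the leaf through that point.

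Write $P=\mu_1\cdots\mu_j$, and let $\lambda_1\leq\lambda_2\leq\cdots$ list the numbers
\[
 \langle\mu,\gamma\rangle=\mu_1\gamma_1+\cdots+\mu_j\gamma_j,\qquad\gamma\in\mathbb Z_{\geq0}^j,
\]
with multiplicity. When $j=0$ we have $P=1$, and the list consists of the single number $0$.

\begin{lemma}\label{lem:leafwise}
A subsheaf $\mathcal S\subset\cP^l_\cF(mL)$ of rank $\rho$ satisfies
\[
 \deg\mathcal S\leq\sum_{i=1}^\rho(m-\lambda_i).
\]
\end{lemma}

\begin{proof}
Refine the filtration of $\cP^l_\cF(mL)$ using the Harder--Narasimhan filtration of $\cF$. Each new quotient is $L^{\otimes m}$ tensored with symmetric powers of the duals of the Harder--Narasimhan quotients of $\cF$, so it is semistable. The slopes of these quotients, repeated according to rank, are the numbers $m-\langle\mu,\gamma\rangle$ with $|\gamma|\leq l$. Apply semistability to each quotient of the induced filtration of $\mathcal S$. This bounds $\deg\mathcal S$ by a sum of $\rho$ of these numbers with distinct indices $\gamma$.
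\end{proof}

The next lemma concerns jets across the leaves. For a line bundle and $\cF=0$ it is the estimate of Lyu--Zhang \cite[Section~2]{LyuZhang}, and we follow their argument.

\begin{lemma}\label{lem:transverse}
Let $\cF\subset T_X$ be a foliation such that $\cN=T_X/\cF$ is semistable of rank $r$ and slope $\mu>0$. Let $\cG$ be a semistable bundle of rank $\rho$ and slope $\sigma\geq0$, and let $U$ be a finite-dimensional space of sections of $\cG$. Suppose that near a general point $\cG$ has a holomorphic frame in which the coefficients of all sections in $U$ are constant along the leaves. Then
\[
 \dim U\leq\rho\binom{r+q}{r},\qquad\text{where }
 q=\Bigl\lceil\frac{(r+1)\sigma}{r\mu}\Bigr\rceil .
\]
\end{lemma}

\begin{proof}
Put $N=\dim U$ and $\mathcal U_0=U\otimes\cO_X$. Let $\mathcal U_{l+1}$ be the kernel of the map from $\mathcal U_0$ to the ordinary bundle of $l$-jets of $\cG$. Jets of sufficiently high order at one point separate the elements of $U$, so $\mathcal U_l=0$ for large $l$.

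The quotient $\cQ_l=\mathcal U_l/\mathcal U_{l+1}$ embeds in $\Sym^l\Omega^1_X\otimes\cG$. Its fibre at a general point consists of the degree-$l$ Taylor terms of those sections in $U$ that vanish there to order at least $l$. By hypothesis these terms involve only coordinates that are constant on leaves. Hence
\[
 \cQ_l\subset\Sym^l\cN^\vee\otimes\cG .
\]
The right-hand side is semistable of slope $\sigma-l\mu$. Writing $b_l=\rk\cQ_l$, we get
\[
 b_l\leq\rho\binom{r+l-1}{l},\qquad \sum_lb_l=N,\qquad
 0=\sum_l\deg\cQ_l\leq N\sigma-\mu\sum_llb_l .
\]
In particular $\sum lb_l\leq\frac r{r+1}qN$. Therefore
\begin{align*}
 \frac{r+q+1}{r+1}\,N&\leq\sum_l(q+1-l)b_l
 \leq\rho\sum_{l=0}^q(q+1-l)\binom{r+l-1}{l}\\
 &=\rho\binom{r+q+1}{r+1}=\frac{r+q+1}{r+1}\,\rho\binom{r+q}{r}.\qedhere
\end{align*}
\end{proof}

\begin{theorem}\label{thm:volume}
Let $(X,L)$ be a normal polarized variety of dimension $n$ with $\mu_n>0$. Let $r$ be the rank of the last Harder--Narasimhan quotient of $T_X$. Then
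\[
 L^n\leq\frac{(1+1/r)^r}{\mu_1\cdots\mu_n}.
\]
\end{theorem}

\begin{proof}
Let $\cF$ be the kernel of the map from $T_X$ to its last Harder--Narasimhan quotient. It has rank $j=n-r$, possibly zero. Fix $m\geq1$. Pull back the Harder--Narasimhan filtration of $\cE_m$ to a filtration
\[
 \cK_m=\cV_0\subset\cV_1\subset\cdots\subset\cV_k=W_m\otimes\cO_X .
\]
A vector field $\xi$ acts on $W_m\otimes\cO_X$ by $u\otimes f\mapsto u\otimes\xi(f)$. We claim that every $\cV_i$ is preserved by the local sections $\xi$ of $\cF$.

First let $\sum u_a\otimes f_a$ be a local section of $\cK_m$, and trivialize $L$. Then $\sum f_aD(u_a)=0$ for every differential operator $D$ generated by functions and sections of $\cF$. Apply $\xi$ to this identity and subtract the identity for $\xi D$. The result is $\sum\xi(f_a)D(u_a)=0$, which proves the claim for $\cV_0$. So $\cF$ acts on $\cE_m$. For $0<i<k$ this action induces an $\cO_X$-linear map
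\[
 \cF\otimes(\cV_i/\cV_0)\longrightarrow\cV_k/\cV_i .
\]
The slopes of $\cF$ are positive, so every slope of the source exceeds every slope of the target. The map vanishes, and the claim follows.

Near a general point, the subspaces of $W_m$ given by the fibres of $\cV_i$ are therefore constant along leaves. Put
\[
 W^{(i)}=\{u\in W_m: u\otimes1\text{ is a section of }\cV_i\}.
\]
Then $W^{(0)}=0$ and $W^{(k)}=W_m$. The quotient $W^{(i)}/W^{(i-1)}$ embeds in the space of sections of the semistable bundle $\cV_i/\cV_{i-1}$. Locally, this bundle and these sections are pulled back from the space of leaves. So Lemma~\ref{lem:transverse} applies. The slopes $\sigma_1\geq\cdots\geq\sigma_{\rho_m}$ of $\cE_m$ are nonnegative because $\cE_m$ is globally generated. With $\kappa=(r+1)/(r\mu_n)$, summing over $i$ gives
\begin{equation}\label{eq:sum-over-slopes}
 \dim W_m\leq\frac1{r!}\sum_{a=1}^{\rho_m}(\kappa\sigma_a+r+1)^r .
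\end{equation}

Lemma~\ref{lem:leafwise} gives $\sum_{a\leq\rho}\sigma_a\leq\sum_{a\leq\rho}(m-\lambda_a)$ whenever $\rho$ is the rank of some $\cV_i/\cV_0$. Between two consecutive such ranks, the left side is affine in $\rho$ and the right side is concave. So the inequality holds for all $\rho\leq\rho_m$. Apply Lemma~\ref{lem:majorization} to \eqref{eq:sum-over-slopes} with $\phi(x)=(\kappa x+r+1)_+^r$. We obtain
\[
 \dim W_m\leq\frac{\kappa^r}{r!}\sum_{\gamma\in\mathbb Z_{\geq0}^j}
 \Bigl(m+\frac{r+1}\kappa-\langle\mu,\gamma\rangle\Bigr)_+^r .
\]
Divide by $m^n$ and let $m\to\infty$. The sum is a Riemann sum, and
\[
 \frac{L^n}{n!}\leq\frac{\kappa^r}{r!}\int_{\mathbb R^j_{\geq0}}\bigl(1-\langle\mu,x\rangle\bigr)_+^r\,dx
 =\frac{\kappa^r}{n!\,\mu_1\cdots\mu_j}.\qedhere
\]
\end{proof}

From now on $X$ and $L=-gK_X$ are as in Theorem~\ref{thm:index}. Then $\mu_1+\cdots+\mu_n=1/g$, and every Weil divisor $B$ satisfies $B\equiv(\deg B)L$. Numerical and $\mathbb Q$-linear equivalence agree, since $H^1(X,\cO_X)=0$ by Kawamata--Viehweg vanishing.

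In the next two lemmas, $\cF$, $\nu$ and $\pi$ are as in Lemma~\ref{lem:foliation}. Let $F$ be a very general fibre of $\pi$, and put
\[
 v=(\nu^*L)^j\cdot F>0 .
\]
Choose a general very ample divisor $A$ on $Y$, and put $\Delta=\nu_*\pi^*A$. This is a nonzero effective divisor on $X$, so it is ample. All its components are tangent to $\cF$.

\begin{lemma}\label{lem:leaf-degree}
We have $v\,\mu_1\cdots\mu_j\leq1$.
\end{lemma}

\begin{proof}
The number $\rho_m$ is the rank of the restriction of $W_m$ to $\nu(F)$. Since $\nu|_F$ is birational onto its image,
\begin{equation}\label{eq:rho}
 \rho_m=\frac{v}{j!}m^j+O(m^{j-1}).
\end{equation}
Choose $a>0$ and $s\in W_a$ such that $\operatorname{div}(s)$ is a multiple of $\Delta$. Given $m$, take $l$ so large that $\cE_k$ embeds in $\cP^l_\cF(kL)$ for all $0\leq k\leq m$. Let $\overline\cE_k$ be its saturation there.

Because $\Delta$ is tangent to $\cF$, every local section of $\cF$ preserves the ideal of $\operatorname{div}(s)$. Hence $J^l(s)$ is divisible by a local equation of $\operatorname{div}(s)$. Multiplication of jets by $J^l(s)$ therefore defines an injective map
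\[
 \cP^l_\cF\bigl((k-a)L\bigr)\otimes\cO_X(\operatorname{div}s)\longrightarrow\cP^l_\cF(kL).
\]
It sends $J^l(u)$ to $J^l(su)$. So for $a\leq k\leq m$ it restricts to an injection $\overline\cE_{k-a}\otimes L^{\otimes a}\to\overline\cE_k$. The cokernel is generically generated by $W_k$, which gives
\[
 \deg\overline\cE_k\geq\deg\overline\cE_{k-a}+a\rho_{k-a}.
\]
All the $\overline\cE_k$ have nonnegative degree. Iterating and using \eqref{eq:rho}, we find
\begin{equation}\label{eq:lower-degree}
 \deg\overline\cE_m\geq a\sum_{1\leq i\leq m/a}\rho_{m-ia}
 =\Bigl(\frac1{j+1}+o(1)\Bigr)m\rho_m .
\end{equation}

Counting lattice points in a simplex shows that $\lambda_i\sim(j!\,Pi)^{1/j}$ as $i\to\infty$. Lemma~\ref{lem:leafwise} and \eqref{eq:rho} thus give
\[
 \deg\overline\cE_m\leq\sum_{i=1}^{\rho_m}(m-\lambda_i)
 =\Bigl(1-\frac j{j+1}(Pv)^{1/j}+o(1)\Bigr)m\rho_m .
\]
Comparison with \eqref{eq:lower-degree} yields $Pv\leq1$.
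\end{proof}

The second inequality in \eqref{eq:two-bounds} uses adjunction on the leaves, as in the log leaves of Araujo--Druel \cite{AD}. The local claim \eqref{eq:theta} below is a form of the known fact that a point through which infinitely many leaves pass is a non-klt singularity of the foliation. We include a proof of the version we need.

\begin{lemma}\label{lem:normal-degree}
We have $\deg(T_X/\cF)\geq\dfrac1{gv}$.
\end{lemma}

\begin{proof}
Let $\tilde\cF=\ker d\pi\subset T_{\tilde X}$. Fix a nonzero rational $j$-vector field $\partial$ tangent to $\cF$. Let $B$ be its divisor as a section of $\det\cF$, and $\tilde B$ its divisor as a section of $\det\tilde\cF$. Write
\[
 K_{\tilde X}=\nu^*K_X+\sum a_EE,\qquad \tilde B=\nu^*B+\sum\theta_EE,
\]
where $E$ runs over the $\nu$-exceptional prime divisors. Put
\[
 d_E=(\nu^*L)^{j-1}\cdot E\cdot F .
\]
This is a nonnegative integer, because $\nu^*L$ is nef and Cartier and $F\not\subset E$.

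Both $-K_{\tilde X}$ and $\tilde B$ restrict to $-K_F$ on $F$. Also $-K_X-B\equiv\deg(T_X/\cF)L$. Intersecting $K_{\tilde X}+\tilde B$ with $(\nu^*L)^{j-1}\cdot F$, we get
\begin{equation}\label{eq:adjunction}
 v\deg(T_X/\cF)=\sum_E(a_E+\theta_E)d_E .
\end{equation}
Some $d_E$ is positive. Indeed, $\nu^*\Delta-\pi^*A$ is $\nu$-exceptional, and its intersection with $(\nu^*L)^{j-1}\cdot F$ equals $v\deg\Delta>0$. Moreover $a_E+1\geq1/g$, since $a_E>-1$ and $ga_E\in\mathbb Z$. By \eqref{eq:adjunction} it now suffices to show that
\begin{equation}\label{eq:theta}
 d_E>0\quad\Longrightarrow\quad\theta_E\geq1 .
\end{equation}

Suppose that $d_E>0$. Choose an affine open set $U\subset X$ meeting $\nu(E)$, an integer $k>0$ and a rational function $h$ with $kB|_U=\operatorname{div}(h)|_U$. Let $U'$ and $\tilde U'$ be the normalizations of $U$ and $\nu^{-1}(U)$ in the field $\mathbb C(X)(h^{1/k})$. The induced map $\nu':\tilde U'\to U'$ is proper and birational. The cover $U'\to U$ is \'etale in codimension one, so $\partial'=h^{-1/k}\partial$ has no poles in codimension one on $U'$. By normality,
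\begin{equation}\label{eq:regular}
 \partial'(df_1\wedge\cdots\wedge df_j)\in\cO(U')
 \qquad\text{for all }f_1,\ldots,f_j\in\cO(U').
\end{equation}

The condition $d_E>0$ implies that $E$ dominates $Y$, and that $(\nu,\pi)|_E$ is generically finite onto its image. So at a general point of $E$ there are local coordinates
\[
 (\tau,x_2,\ldots,x_j,y_1,\ldots,y_{n-j})
\]
such that $E=\{\tau=0\}$, the $x_i$ belong to $\cO(U)$, and the $y_i$ are pulled back from $Y$. Let $E'\subset\tilde U'$ be a prime divisor over $E$, with ramification index $e$. Near a general point $p$ of $E'$ we have analytic coordinates $(t,x,y)$ with $\tau=t^e$. The order of $\partial$ along $E$ is $\theta_E+\ord_E(h)/k$, and $\partial_\tau=e^{-1}t^{1-e}\partial_t$. Hence
\[
 \partial'=\varphi\,t^{1-c}\,\partial_t\wedge\partial_{x_2}\wedge\cdots\wedge\partial_{x_j},
 \qquad c=e(1-\theta_E)\in\mathbb Z,
\]
where $\varphi$ is a unit near $p$. By \eqref{eq:regular}, the derivation
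\[
 D(f)=\partial'(df\wedge dx_2\wedge\cdots\wedge dx_j)=\varphi\,t^{1-c}\,\partial_tf
\]
preserves $\cO(U')$.

Assume that $\theta_E<1$, so that $c\geq1$. If $f\in\cO(U')$ is nonzero and $\ord_{E'}f>0$, then $\ord_{E'}Df=\ord_{E'}f-c$. No element of $\cO(U')$ has negative order along $E'$. Applying $D$ repeatedly, we see that $c$ divides the order of every nonzero element of $\cO(U')$. The fraction field of this ring contains an element of order one, so $c=1$. Thus $D$ is a holomorphic vector field near $p$, transverse to $E'$.

The divisor $E'$ is contracted by $\nu'$, so there are distinct points $p_1,p_2\in E'$ near $p$ with $\nu'(p_1)=\nu'(p_2)$. Then $D^if(p_1)=D^if(p_2)$ for all $f\in\cO(U')$ and all $i\geq0$. If $\Phi_\zeta$ is the local flow of $D$, Taylor's formula gives
\[
 \nu'(\Phi_\zeta(p_1))=\nu'(\Phi_\zeta(p_2))\qquad\text{for small }\zeta .
\]
For small $\zeta\neq0$, the points $\Phi_\zeta(p_1)$ and $\Phi_\zeta(p_2)$ are distinct and lie outside $E'$. But near the general point $p$ the exceptional locus of $\nu'$ is $E'$, and $\nu'$ is injective outside its exceptional locus. This contradiction proves \eqref{eq:theta}.
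\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:index}]
We first check that $\mu_n>0$. We have $\mu_1>0$, since the slopes add up to $1/g$. Suppose that $\mu_n\leq0$, and let $\cF$ be the term of the Harder--Narasimhan filtration that carries exactly the positive slopes. Then $0\neq\cF\neq T_X$ and $\deg(T_X/\cF)\leq0$, contrary to Lemma~\ref{lem:normal-degree}.

Let $r$ be as in Theorem~\ref{thm:volume}, and put
\[
 P_l=\mu_1\cdots\mu_l,\qquad R_l=\mu_{l+1}+\cdots+\mu_n .
\]
We claim that
\begin{equation}\label{eq:product-sum}
 P_l\leq gR_l\qquad(0\leq l\leq n-r).
\end{equation}
For $l=0$ both sides equal $1$. If $l$ is the rank of a nonzero proper term of the filtration, Lemmas~\ref{lem:leaf-degree} and~\ref{lem:normal-degree} give $P_l\leq1/v\leq gR_l$. Between two consecutive ranks, $P_l$ is a geometric progression and hence convex in $l$, while $R_l$ is affine in $l$. This proves \eqref{eq:product-sum}.

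Next we show that
\begin{equation}\label{eq:partial-sums}
 \mu_1+\cdots+\mu_l\leq z_1+\cdots+z_l\qquad(0\leq l<n).
\end{equation}
By \eqref{eq:sylvester}, this is equivalent to $R_l\geq1/t_{l+1}$. For $l\leq n-r$ we use induction on $l$, following \cite{Sound}. The case $l=0$ is trivial. If $P_l\geq z_1\cdots z_l=g/t_{l+1}$, then \eqref{eq:product-sum} gives the assertion. Otherwise let $k\leq l$ be the largest index such that
\[
 \mu_k\cdots\mu_l\leq z_k\cdots z_l .
\]
For $k\leq i<l$ we have $\mu_{i+1}\cdots\mu_l>z_{i+1}\cdots z_l$. Dividing, we get $\mu_k\cdots\mu_i\leq z_k\cdots z_i$ for all $k\leq i\leq l$. Lemma~\ref{lem:majorization}, applied to the logarithms with $\phi=\exp$, gives
\[
 \mu_k+\cdots+\mu_l\leq z_k+\cdots+z_l .
\]
Adding \eqref{eq:partial-sums} for $k-1$ completes the induction.

For the remaining values of $l$, put $T=t_{n-r+1}$ and write $l=n-r+i$ with $0<i<r$. The last $r$ slopes are equal, so
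\begin{equation}\label{eq:last-block}
 R_l=\frac{r-i}rR_{n-r}\geq\frac{r-i}{rT}.
\end{equation}
Since $r/(r-i)\leq i+1\leq2^i$ and $t_{l+1}\geq2^iT$, we get $R_l\geq1/t_{l+1}$. This proves \eqref{eq:partial-sums}, which is the first assertion of the theorem.

We turn to the volume. By \eqref{eq:partial-sums} and \eqref{eq:last-block}, the partial sums of $(\mu_1,\ldots,\mu_n)$ are bounded by those of
\[
 \Bigl(z_1,\ldots,z_{n-r},\frac1{rT},\ldots,\frac1{rT}\Bigr).
\]
Both sequences have total sum $1/g$. Lemma~\ref{lem:majorization} with $\phi=-\log$ gives
\begin{equation}\label{eq:product}
 \mu_1\cdots\mu_n\geq\frac gT\cdot\frac1{(rT)^r}.
\end{equation}
Theorem~\ref{thm:volume} now yields
\[
 L^n\leq\frac{C_r}g,\qquad C_r:=(r+1)^r\,t_{n-r+1}^{\,r+1}.
\]
Since $C_1=2t_n^2$, it is enough to show that $C_{r+1}\leq C_r$ for $1\leq r<n$. With $t=t_{n-r}$, this inequality reads
\begin{equation}\label{eq:monotone}
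 \frac{(r+2)^{r+1}}{(r+1)^r}\leq\frac{(t+1)^{r+1}}t .
\end{equation}
The right side is increasing for $t\geq1$, so it is at least $2^{r+1}$. For $r=2$ the left side is $64/9<8$. For $r\geq3$ it is less than $3(r+1)<2^{r+1}$. For $r=1$, inequality \eqref{eq:monotone} holds as soon as $t_{n-1}\geq2$, which is the case unless $(n,g)=(2,1)$. Hence $L^n\leq2t_n^2/g$.

Finally, consider $X_0=\mathbb P(1,1,w_1,\ldots,w_{n-1})$ with $w_i=2t_nz_i$. These weights are integers dividing $2t_n$, because $t_n=g\prod_{i<n}(t_i+1)$. The variety $X_0$ is a $\mathbb Q$-factorial klt Fano variety of Picard number one. By \eqref{eq:sylvester} its weights add up to $2t_n/g$. So $L=-gK_{X_0}=\cO(2t_n)$ is Cartier, and
\[
 L^n=\frac{(2t_n)^n}{w_1\cdots w_{n-1}}=\frac{2t_n}{z_1\cdots z_{n-1}}=\frac{2t_n^2}g .
\]
For $l<n$, the Euler sequence embeds $\bigoplus_{i\leq l}\cO(w_i)$ in $T_{X_0}$. This subsheaf has degree $z_1+\cdots+z_l$, so equality also holds in \eqref{eq:partial-sums}.
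\end{proof}

\begin{corollary}[=Theorem \ref{thm:main-intro}]\label{cor:gorenstein}
For $n\geq3$, the maximal anticanonical volume of a $\mathbb Q$-factorial Gorenstein canonical Fano $n$-fold of Picard number one is $2(s_n-1)^2$.
\end{corollary}

\begin{proof}
When $K_X$ is Cartier, $X$ is klt if and only if it is canonical. Apply Theorem~\ref{thm:index} with $g=1$, where $t_n=s_n-1$.
\end{proof}

\begin{remark}
The proof determines the slopes of any extremal variety. Suppose that $L^n=2t_n^2/g$ and $t_{n-1}>2$; the latter always holds for $n\geq4$. Then \eqref{eq:monotone} is strict, so $r=1$. Equality in \eqref{eq:product} and the strict convexity of $-\log$ give
\[
 (\mu_1,\ldots,\mu_n)=\Bigl(\frac1{t_1+1},\ldots,\frac1{t_{n-1}+1},\frac1{t_n}\Bigr).
\]
So $X$ carries a complete flag of algebraic foliations. By \eqref{eq:two-bounds}, the general leaf of dimension $j<n$ has degree $(t_1+1)\cdots(t_j+1)$, exactly as on $X_0$. The uniqueness part of Nill's conjecture predicts that $X\simeq X_0$ when $g=1$, and we leave this open.
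\end{remark}

\begin{thebibliography}{99}

\bibitem{AD}
C.~Araujo and S.~Druel, \emph{On Fano foliations}, Adv. Math. \textbf{238} (2013), 70--118.

\bibitem{AKN}
G.~Averkov, J.~Kr\"umpelmann and B.~Nill, \emph{Largest integral simplices with one interior integral point: solution of Hensley's conjecture and related results}, Adv. Math. \textbf{274} (2015), 118--166.

\bibitem{BKN}
G.~Balletti, A.~Kasprzyk and B.~Nill, \emph{On the maximum dual volume of a canonical Fano polytope}, Forum Math. Sigma \textbf{10} (2022).

\bibitem{Bauerle}
A.~B\"auerle, \emph{Sharp degree bounds for fake weighted projective spaces}, Electron. J. Combin. \textbf{31} (2024).

\bibitem{Birkar}
C.~Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. (2) \textbf{193} (2021), 347--405.

\bibitem{BM}
F.~Bogomolov and M.~McQuillan, \emph{Rational curves on foliated varieties}, in: Foliation Theory in Algebraic Geometry, Simons Symposia, Springer, 2016, 21--51.

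\bibitem{Flenner}
H.~Flenner, \emph{Restrictions of semistable bundles on projective varieties}, Comment. Math. Helv. \textbf{59} (1984), 635--650.

\bibitem{HMX}
C.~Hacon, J.~McKernan and C.~Xu, \emph{ACC for log canonical thresholds}, Ann. of Math. (2) \textbf{180} (2014), 523--571.

\bibitem{HL}
D.~Huybrechts and M.~Lehn, \emph{The Geometry of Moduli Spaces of Sheaves}, 2nd ed., Cambridge University Press, 2010.

\bibitem{IK}
O.~Izhboldin and L.~Kurliandchik, \emph{Unit fractions}, Amer. Math. Soc. Transl. Ser. 2 \textbf{166} (1995), 193--200.

\bibitem{JLL}
C.~Jiang, H.~Liu and J.~Liu, \emph{Optimal upper bound for degrees of canonical Fano threefolds of Picard number one}, preprint, 2025.

\bibitem{KST}
S.~Kebekus, L.~Sol\'a Conde and M.~Toma, \emph{Rationally connected foliations after Bogomolov and McQuillan}, J. Algebraic Geom. \textbf{16} (2007), 65--81.

\bibitem{LiuLiu}
H.~Liu and J.~Liu, \emph{Kawamata--Miyaoka type inequality for $\mathbb Q$-Fano varieties with canonical singularities}, J. Reine Angew. Math. \textbf{819} (2025).

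\bibitem{LyuZhang}
K.~Lyu and K.~Zhang, \emph{Quantized volume comparison for Fano manifolds, II}, arXiv:2608.17397.

\bibitem{Nill}
B.~Nill, \emph{Volume and lattice points of reflexive simplices}, Discrete Comput. Geom. \textbf{37} (2007), 301--320.

\bibitem{Prokhorov}
Yu.~Prokhorov, \emph{The degree of Fano threefolds with canonical Gorenstein singularities}, Sb. Math. \textbf{196} (2005), 77--114.

\bibitem{RanClemens}
Z.~Ran and H.~Clemens, \emph{A new method in Fano geometry}, Internat. Math. Res. Notices (2000), no.~10, 527--549.

\bibitem{Sound}
K.~Soundararajan, \emph{Approximating $1$ from below using $n$ Egyptian fractions}, arXiv:math/0502247.

\end{thebibliography}

\end{document}
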